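\documentclass[10pt]{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\abs}[1]{\left\lvert #1 \right\rvert}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\cl}[1]{\overline{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\allowdisplaybreaks

\begin{document}

\title[Interpolating sequences for $H^\infty_\Gamma$]{Carleson's interpolation theorem \\ and Fuchsian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Carleson's condition for interpolation makes sense in every uniform algebra, and it is known to be sufficient on finite Riemann surfaces, balls and polydisks. We show that it is not sufficient in general. It fails for the fixed-point algebra $H^\infty_\Gamma$ of a Fuchsian group of Widom type, and the constants in the polydisk theorem of Berndtsson, Chang and Lin grow at least like a power of the dimension. We also find the correct exponent. If $d$ is the Carath\'eodory distance, then separation and a uniform bound on the sums $\sum_k e^{-p\,d(x_j,x_k)}$ imply interpolation for every Fuchsian group precisely when $p\leq 1/2$. Carleson's condition is the case $p=1$. In contrast, we prove that on an arbitrary plane domain Carleson's condition is sufficient up to a logarithmic factor, with constants independent of the domain.
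\end{abstract}

\maketitle

\section{Introduction}\label{introduction}

\subsection{Motivation}
This paper is about the extent to which an interpolation problem with many nodes is controlled by its two-node subproblems. Let $A$ be a uniform algebra of functions on a set $X$. The two-node problems are described by the Gleason distance
\[
\rho(x,y):=\sup\{\abs{f(x)}\,:\,f\in A,\ \norm{f}_\infty\leq 1,\ f(y)=0\}.
\]
A sequence $(x_j)$ in $X$ is \textit{interpolating} if every bounded sequence has the form $(f(x_j))$ with $f\in A$. The model for our question is the following result~\cite{carleson}.

\begin{thm}[Carleson]
A sequence $(x_j)$ in the unit disk is interpolating for $H^\infty$ if and only if
\begin{equation}\label{C}
\inf_j\prod_{k\neq j}\rho(x_j,x_k)>0.
\end{equation}
\end{thm}

Now let $\Gamma$ be a Fuchsian group and let $H^\infty_\Gamma$ be the algebra of $\Gamma$-invariant functions in $H^\infty$. Raghupathi~\cite{raghupathi} extended Abrahamse's theorem~\cite{abrahamse} to a class of groups that he calls \textit{admissible}, which contains the finitely generated groups of convergence type. For these groups, the unit ball of $H^\infty_\Gamma$ contains a solution of $f(z_j)=w_j$ if and only if $[(1-w_i\cl{w_j})K^\sigma(z_i,z_j)]\geq0$ for every character $\sigma$. Here $K^\sigma$ is the kernel of the character automorphic Hardy space. For torsion-free $\Gamma$ the case of two nodes reads
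\[
1-\rho(z,w)^2=\sup_{\sigma\in\hat\Gamma}\frac{\abs{K^\sigma(z,w)}^2}{K^\sigma(z,z)K^\sigma(w,w)}.
\]
Thus~\eqref{C} is a condition on the $2\times2$ minors of Abrahamse's matrices. One would like to know whether it controls the full matrices, in a way that does not depend on the group.

Condition~\eqref{C} is known to be sufficient in many settings: see Stout~\cite{stout}, for finite Riemann surfaces; Narita~\cite{narita}, for certain infinitely connected plane domains; Berndtsson~\cite{berndtsson}, for the ball; and Berndtsson, Chang and Lin~\cite{bcl}, for the polydisk, where it is not necessary. Whether it is sufficient in every uniform algebra is a question that goes back at least to~\cite{bcl}, and it is tied to the dependence of the polydisk constants on the dimension. Galindo, Lindstr\"om and Miralles~\cite{glm} reduced the question for dual uniform algebras to the unit ball of $c_0$. To our knowledge it has remained open.

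We answer this question in the negative, and we show that a counterexample can be found among the algebras $H^\infty_\Gamma$. We also determine, up to logarithms, what has to replace~\eqref{C}, both for arbitrary Fuchsian groups and for arbitrary plane domains.

\subsection{Notation}
We write $\bb{D}$ for the unit disk, $\bb{T}$ for the circle and $\bb{H}$ for the right half-plane. Normalized Lebesgue measure on $\bb{T}$ is $m$, and $P_a$ is the Poisson kernel at $a\in\bb{D}$. The hyperbolic distance $h$ is normalized so that $h(0,r)=\log\frac{1+r}{1-r}$ in $\bb{D}$. In $\bb{H}$ we then have
\begin{equation}\label{cosh}
2\cosh h(a,b)=2+\frac{\abs{a-b}^2}{\re a\,\re b},\qquad \frac{\re a}{\re b}\leq e^{h(a,b)}.
\end{equation}

By a \textit{dual algebra} we mean a unital algebra $A$ of bounded functions on a set $X$ whose closed unit ball, in the supremum norm, is compact for pointwise convergence. Examples are $H^\infty_\Gamma$, and $H^\infty(X)$ when $X$ is a complex manifold or the open unit ball of a Banach space. In a dual algebra the supremum defining $\rho$ is attained. The \textit{Carath\'eodory distance} is
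\[
d(x,y):=\log\frac{1+\rho(x,y)}{1-\rho(x,y)}.
\]
Given $a,b\in\bb{D}$, the unit ball of $A$ contains a function with $f(x)=a$ and $f(y)=b$ if and only if $h(a,b)\leq d(x,y)$.

For a sequence $(x_j)$ we abbreviate $\rho(x_j,x_k)$ and $d(x_j,x_k)$ to $\rho_{jk}$ and $d_{jk}$. The sequence is \textit{separated} if $\inf_{j\neq k}\rho_{jk}>0$. Since $e^{-d}\leq1-\rho\leq2e^{-d}$, condition~\eqref{C} holds if and only if the sequence is separated and
\[
\sup_j\sum_{k\neq j}e^{-d_{jk}}<\infty.
\]
The \textit{interpolation constant} of a finite set is the least $M$ such that all data of modulus at most $1$ have an interpolant of norm at most $M$. By compactness and the open mapping theorem, a sequence is interpolating for a dual algebra if and only if the constants of its finite subsets are bounded.

Let $W=\bb{D}/\Gamma$ be a Riemann surface with Green's function $g$, and fix $o\in W$. Let $b(t)$ be the first Betti number of $\{g(\cdot,o)>t\}$. The surface and the group are of \textit{Widom type} if $\int_0^\infty b(t)\,dt<\infty$. By Widom's theorem~\cite{widom}, this holds exactly when every character of $\Gamma$ admits a nonzero bounded character automorphic function.

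\subsection{Outline of our work}
Our main result is the following.

\begin{thm}\label{main}
There exist a torsion-free Fuchsian group $\Gamma$ of Widom type and a sequence in $\bb{D}$ with the following properties relative to $H^\infty_\Gamma$.
\begin{enumerate}
\item Condition~\eqref{C} holds, and $\prod_{k\neq j}\rho_{jk}\to1$ as $j\to\infty$.
\item For every $q>2$ we have $\sup_j\sum_{k\neq j}d_{jk}^{-q}e^{-d_{jk}/2}<\infty$.
\item The sequence is not interpolating, and is not a finite union of interpolating sequences.
\end{enumerate}
\end{thm}

Part (2) shows that no exponent $p>1/2$ in $\sum_k e^{-pd_{jk}}$ is sufficient. In Section~\ref{partitions} we show that the exponent $1/2$ is. This fact is elementary and may well be known.

\begin{prop}\label{half}
In any dual algebra, a separated sequence that satisfies $\sup_j\sum_{k\neq j}e^{-d_{jk}/2}<\infty$ is interpolating.
\end{prop}

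The central estimate, Theorem~\ref{bessel}, concerns an explicit set of points in a polydisk and is proved in Section~\ref{polydisk}. In Section~\ref{curves} we transfer it to finite Riemann surfaces. The method shows that the Pick problems solved in~\cite{raghupathi} approximate all others.

\begin{thm}\label{universal}
Let $x_1,\ldots,x_n$ be distinct characters of a uniform algebra $A$ and let $\eta>0$. There exist an admissible group $\Gamma$ and points $z_1,\ldots,z_n\in\bb{D}$ such that, for every $w\in\bb{C}^n$, the numbers
\[
\inf\{\norm{f}_\infty:f\in A,\ f(x_j)=w_j\}\quad\text{and}\quad\inf\{\norm{f}_\infty:f\in H^\infty_\Gamma,\ f(z_j)=w_j\}
\]
agree up to a factor of $1+\eta$.
\end{thm}

In Section~\ref{failure} we assemble these surfaces into one and prove Theorem~\ref{main}. In Section~\ref{plane} we return to Abrahamse's setting of plane domains, where the critical exponent turns out to be $1$. No assumption is made on the connectivity or on the boundary.

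\begin{thm}\label{planar}
Let $\Omega\subseteq\bb{C}$ be a domain and let $q>1$. Suppose that a sequence in $\Omega$ satisfies, relative to $H^\infty(\Omega)$,
\[
\inf_{j\neq k}\rho_{jk}\geq\delta>0,\qquad \sup_j\sum_{k\neq j}(1+d_{jk})^qe^{-d_{jk}}\leq Q<\infty.
\]
Then it is interpolating, with a constant that depends only on $\delta$, $q$ and $Q$.
\end{thm}

No exponent $p>1$ can be sufficient here, as a maximal separated subset of the disk shows. Finally, Section~\ref{examples} contains two examples in polydisks and the questions that we have not been able to settle.

\section{Partitions of unity}\label{partitions}

Throughout this section $A$ is a dual algebra. We produce interpolants from functions whose moduli have a bounded sum, as in the work of P.~Beurling and Jones; see~\cite[Chapter~VII]{garnett} and~\cite{jones}.

\begin{lemma}\label{beurling}
Suppose that $x_1,\ldots,x_n$ satisfy $\prod_{k\neq j}\rho_{jk}\geq\delta$ for all $j$. If there exist $h_j\in A$ with $\abs{h_j(x_j)}\geq1$ and $\sum_j\abs{h_j}\leq M$ on $X$, then the interpolation constant is at most $M/\delta$.
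\end{lemma}

\begin{proof}
A product of two-point extremal functions gives $B_j$ in the unit ball with $\abs{B_j(x_j)}\geq\delta$ and $B_j(x_k)=0$ for $k\neq j$. The function $\sum_jw_jB_jh_j/(B_jh_j)(x_j)$ interpolates the data $(w_j)$.
\end{proof}

The next lemma builds such functions from two-point problems. It lets us divide the distance between two nodes unequally, and use only some of the pairs. A set of vertices of a graph is \textit{independent} if no two of them are joined.

\begin{lemma}\label{tournament}
Let a graph on $\{1,\ldots,n\}$ be given. For every edge $\{j,k\}$, let $a_{jk},a_{kj}\geq0$ satisfy $a_{jk}a_{kj}=e^{-d_{jk}}$. Then there exist $U_1,\ldots,U_n\in A$ such that:
\begin{enumerate}
\item $U_j(x_j)\geq\exp(-2\sum_ka_{jk})$, where $k$ runs over the neighbors of $j$;
\item for every set $S$ of vertices, $\sum_{j\in S}\abs{U_j}$ is bounded on $X$ by the largest size of an independent subset of $S$.
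\end{enumerate}
\end{lemma}

\begin{proof}
For each edge choose $f$ in the unit ball with
\[
f(x_j)=\frac{1-a_{jk}}{1+a_{jk}},\qquad f(x_k)=-\frac{1-a_{kj}}{1+a_{kj}}.
\]
This is possible because the two values are at hyperbolic distance $d_{jk}$; if $d_{jk}=\infty$ we take a pointwise limit. Put $u_{jk}=(1+f)^2/4$ and $u_{kj}=(1-f)^2/4$. Then
\[
\abs{u_{jk}}+\abs{u_{kj}}=\tfrac12(1+\abs{f}^2)\leq1,\qquad u_{jk}(x_j)=(1+a_{jk})^{-2},\qquad u_{kj}(x_k)=(1+a_{kj})^{-2}.
\]
Let $U_j$ be the product of $u_{jk}$ over the neighbors $k$ of $j$. This gives (1).

For (2), fix $x\in X$. Independently for each edge $\{j,k\}$, award the edge to $j$ with probability $\abs{u_{jk}(x)}$, to $k$ with probability $\abs{u_{kj}(x)}$, and otherwise to neither. Then $\abs{U_j(x)}$ is the probability that $j$ is awarded all of its edges. The vertices for which this happens form an independent set, and (2) follows on taking expectations.
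\end{proof}

\begin{proof}[Proof of Proposition~\ref{half}]
The hypothesis implies~\eqref{C}. On a finite subset of the sequence apply Lemma~\ref{tournament} to the complete graph, with $a_{jk}=e^{-d_{jk}/2}$. Then $\sum_j\abs{U_j}\leq1$, and the numbers $U_j(x_j)$ have a positive lower bound that is independent of the subset. Now apply Lemma~\ref{beurling}.
\end{proof}

\section{Representing measures on the polydisk}\label{polydisk}

\subsection{The nodes}
Let $n\geq2$ and $R\geq e$, and put $L=\log R$ and $N=\binom n2$. We identify $\bb{D}^N$ with $\bb{H}^N$, and we index the coordinates by the pairs $(i,j)$ with $1\leq i<j\leq n$. Let $x_0=(1,\ldots,1)$, and for $1\leq l\leq n$ define $x_l\in\bb{H}^N$ by
\begin{equation}\label{nodes}
(x_l)_{ij}=\begin{cases}R & l=i,\\ 1/R & l=j,\\ 1&\text{otherwise.}\end{cases}
\end{equation}
We write $X(n,R)=\{x_1,\ldots,x_n\}$. The coordinate $(i,j)$ shows that
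\begin{equation}\label{far}
d(x_i,x_j)\geq h(R,1/R)=2L\qquad(1\leq i<j\leq n).
\end{equation}
Hence Carleson's condition allows $n$ to be of the order of $R^2$. We will see that interpolation breaks down once $n$ is much larger than $RL^2$.

\subsection{A Bessel inequality}
The plan is to represent $x_1,\ldots,x_n$ by independent densities on one probability space. A holomorphic map from $\bb{D}^n$ that sent points on the axes to the $x_l$ would do this, but it would decrease distances and so could not give a counterexample. We use instead a map that is holomorphic in each variable only when the later variables take one of two values. This triangular structure is similar to that of a Hardy martingale~\cite{garling}.

\begin{thm}\label{bessel}
Every $f\in H^\infty(\bb{H}^N)$ satisfies
\[
\sum_{l=1}^n\abs{f(x_l)-f(x_0)}^2\leq R(1+\log R)^2\norm{f}_\infty^2.
\]
\end{thm}

\begin{proof}
Put
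\[
Y=2R(1+L)^2,\qquad t=\frac{Y-1}{Y+1},\qquad\theta=\frac{L}{\log Y},\qquad s(y)=\left(\frac{1+y}{1-y}\right)^\theta.
\]
Then $h(0,t)=\log Y$, $s(0)=1$ and $s(t)=R$. The function $s$ is holomorphic on $\bb{D}$ and continuous on $\Delta:=\cl{\bb{D}}\setminus\{\pm1\}$. It takes its values in the sector $S=\{w\neq0:\abs{\arg w}\leq\theta\pi/2\}$.

Since $\log Y\geq L+1$, we have $\cos(\theta\pi/2)\geq1-\theta\geq(1+L)^{-1}$. By~\eqref{cosh}, every $w\in S$ therefore satisfies
\begin{equation}\label{displacement}
e^{h(w,w/R)}\leq2+\frac{(R-1)^2}{R}\frac{\abs{w}^2}{(\re w)^2}\leq2+R(1+L)^2<Y.
\end{equation}
Let $\phi_w(\zeta)=(\zeta-w)/(\zeta+\cl{w})$, which maps $\bb{H}$ conformally onto $\bb{D}$. Inequality~\eqref{displacement} says that $\abs{\phi_w(w/R)}<t$. We may thus define
\[
\Phi:S\times\cl{\bb{D}}\to\bb{H},\qquad\Phi(w,y)=\phi_w^{-1}\left(\frac yt\,\phi_w(w/R)\right).
\]
This map is continuous, and it is holomorphic in $y$. It is not holomorphic in $w$, but
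\begin{equation}\label{twovalues}
\Phi(w,0)=w,\qquad\Phi(w,t)=w/R.
\end{equation}

Given $f$, define a bounded continuous function on $\Delta^n$ by
\[
g(y_1,\ldots,y_n)=f\Big(\big(\Phi(s(y_i),y_j)\big)_{i<j}\Big).
\]
Let $e_1,\ldots,e_n$ be the standard basis of $\bb{C}^n$. From~\eqref{nodes} and~\eqref{twovalues} we get $g(0)=f(x_0)$ and $g(te_l)=f(x_l)$.

Fix $y_1,\ldots,y_{k-1}\in\Delta$ and $y_{k+1},\ldots,y_n\in\{0,t\}$. We claim that $g$ is holomorphic in $y_k\in\bb{D}$. Indeed, for $i<k$ the coordinate $(i,k)$ is holomorphic in $y_k$. For $j>k$ the coordinate $(k,j)$ equals $s(y_k)$ or $s(y_k)/R$, by~\eqref{twovalues}. The other coordinates do not involve $y_k$.

We can therefore apply the Poisson formula in $y_n$, then in $y_{n-1}$, and so on, to obtain
\[
\int_{\bb{T}^n}g(y)\prod_{k=1}^nP_{b_k}(y_k)\,dm^n(y)=g(b)\qquad\text{for all }b\in\{0,t\}^n.
\]
In particular,
\[
f(x_l)-f(x_0)=\int_{\bb{T}^n}g(y)\,(P_t(y_l)-1)\,dm^n(y).
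\]
The functions $P_t(y_l)-1$ are mutually orthogonal in $L^2(\bb{T}^n)$, and each has squared norm
\[
\frac{2t^2}{1-t^2}=\frac{(Y-1)^2}{2Y}\leq\frac Y2.
\]
Since $\norm{g}_2\leq\norm{f}_\infty$, the result follows from Bessel's inequality.
\end{proof}

\begin{cor}\label{lower}
If a subset of $X(n,R)$ has $k\geq2$ elements and interpolation constant $M$, then $k\leq M^2R(1+\log R)^2$.
\end{cor}

\begin{proof}
Take the $k$-th roots of unity as data. They satisfy $\sum_l\abs{w_l-c}^2\geq k$ for every $c\in\bb{C}$.
\end{proof}

\section{Quotients of $H^\infty_\Gamma$}\label{curves}

A curve in the polydisk usually carries more bounded functions than the polydisk does. We now find curves for which the difference is almost invisible at a given finite set. Averaging over the fibers of a branched covering of high degree is the idea behind Cole's counterexample to the corona theorem~\cite[Chapter~4]{gamelin2}. The weights in our averages are products of Clark measures~\cite{clark}.

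\begin{prop}\label{curve}
Let $X\subseteq\bb{D}^N$ be finite and let $\eta>0$. There exist a connected smooth curve $V\subseteq\bb{D}^N$ containing $X$, a proper holomorphic map $u:V\to\bb{D}$ vanishing on $X$, and a number $r<1$ such that:
\begin{enumerate}
\item $u$ has finitely many critical values, all in $r\bb{D}$, and $V(r):=u^{-1}(r\bb{D})$ is connected;
\item every function in the unit ball of $H^\infty(V(r))$ agrees on $X$ with a function $F\in H^\infty(\bb{D}^N)$ such that $\norm{F}_\infty\leq1+\eta$.
\end{enumerate}
\end{prop}

\begin{proof}
\textit{The curves.} Choose a dense sequence of distinct points $a_1=0,a_2,\ldots$ in $\bb{D}$ that includes all coordinates of points of $X$. Let $Z_k=\{a_1,\ldots,a_k\}$, with $k$ so large that $X\subseteq Z_k^N$. Let $B$ be the Blaschke product with simple zeros at $Z_k$. Its critical values in $\bb{D}$ are nonzero and finite in number, and $B'\neq0$ on $\bb{T}$. Hence there are unimodular constants $c_1,\ldots,c_N$ such that no two of the functions $c_iB$ have a common critical value in $\bb{D}$. Put
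\[
V_k=\{z\in\bb{D}^N:c_1B(z_1)=\cdots=c_NB(z_N)\},
\]
and let $u(z)$ be the common value. At a point of $V_k$ at most one coordinate is a critical point of $B$. That coordinate, or any coordinate if there is none, is a local parameter. Thus $V_k$ is smooth, and $u$ is a finite branched covering with $u^{-1}(0)=Z_k^N$. It extends to an unbranched covering over a neighborhood of $\bb{T}$.

\textit{A Poisson formula.} For $a\in Z_k$ let
\[
q_a(\zeta)=\frac{B(\zeta)}{B'(\zeta)}\,\frac{1-\abs{a}^2}{(\zeta-a)(1-\cl{a}\zeta)}.
\]
Then $q_a(a)=1$, the function $q_a$ vanishes on the rest of $Z_k$, and $B'q_a$ is holomorphic on $\cl{\bb{D}}$. On the circle $\zeta B'/B=\abs{B'}$, so that $q_a=P_a/\abs{B'}$ there.

Let $f\in H^\infty(V_k)$ and $x\in Z_k^N$. The function
\[
\tau(\lambda)=\sum_{u(z)=\lambda}f(z)\prod_{i=1}^Nq_{x_i}(z_i)
\]
is holomorphic away from the critical values of $u$, and is bounded near $\bb{T}$. Near a critical value $\lambda_0$, at most one factor in each summand is unbounded. That factor is $O(\abs{\lambda-\lambda_0}^{-1+1/e})$, where $e$ is the order of ramification. The singularities of $\tau$ are therefore removable. Since $\tau(0)=f(x)$, the mean value theorem gives
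\begin{equation}\label{poisson}
f(x)=\int_{\bb{T}^N}f(z)\prod_{i=1}^NP_{x_i}(z_i)\,d\mu_k(z),\qquad x\in Z_k^N.
\end{equation}
Here $f$ also denotes the boundary function, and $\mu_k$ is the positive measure defined by
\[
\int\varphi\,d\mu_k=\int_{\bb{T}}\sum_{u(z)=\lambda}\varphi(z)\prod_{i=1}^N\abs{B'(z_i)}^{-1}\,dm(\lambda).
\]
Taking $f=1$ and $x=0$ shows that $\mu_k$ is a probability measure. The boundary of each component of $V_k$ covers $\bb{T}$, and so has positive measure. Applying~\eqref{poisson} to the indicator function of a component shows that it contains $0$. Hence $V_k$ is connected.

\textit{Passage to the limit.} Let $f_k$ lie in the unit ball of $H^\infty(V_k)$, for infinitely many $k$. Along a subsequence, $\mu_k\to\mu$ and $f_k\mu_k\to\nu$ in the weak$^\ast$ topology, and $\abs{\nu}\leq\mu$. By~\eqref{poisson} the Poisson integral of $\mu$ equals $1$ on a dense subset of $\bb{D}^N$, hence everywhere. So the Poisson integral $F$ of $\nu$ satisfies $\abs{F}\leq1$. Moreover, $f_k\to F$ at every point of the dense set $\bigcup_kZ_k^N$.

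Formula~\eqref{poisson}, applied to $z_if_k$, shows that the Poisson integral of $z_i\nu$ is $z_iF$. Thus $F$ and $z_iF$ are both harmonic in $z_i$, which forces $\partial F/\partial\cl{z_i}=0$. We conclude that $F$ is holomorphic.

The difference $f_k-F$ tends to $0$ on $X$, so it can be interpolated there by polynomials whose norms tend to $0$. As the sequence $(f_k)$ was arbitrary, the following holds for all large $k$: every function in the unit ball of $H^\infty(V_k)$ agrees on $X$ with a function in $H^\infty(\bb{D}^N)$ of norm at most $1+\eta/2$. Fix such a $k$ and put $V=V_k$.

If (2) failed for a sequence $r\to1$, then a normal limit of the offending functions, together with the same polynomial correction, would contradict the choice of $V$. So (2) holds for all $r$ close to $1$. Finally, when $r\bb{D}$ contains all critical values, $V(r)$ is homeomorphic to $V$ and is therefore connected.
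\end{proof}

The surface $V$ is hyperbolic and has a finitely generated fundamental group. Since it carries nonconstant bounded functions, $V=\bb{D}/\Gamma$ for a finitely generated group of convergence type. Such a group is admissible.

\begin{proof}[Proof of Theorem~\ref{universal}]
Write $\norm{w}_A$ for the first infimum in the statement. Choose $f_1,\ldots,f_N\in A$ of norm less than $1$ such that the absolutely convex hull of the vectors $(f_i(x_j))_j$ contains $\{w:\norm{w}_A\leq(1+\eta)^{-1}\}$. The $n$ points $(f_1(x_j),\ldots,f_N(x_j))\in\bb{D}^N$ are distinct. Let $\norm{w}'$ be the corresponding quotient norm for $H^\infty(\bb{D}^N)$.

Linear functions show that $\norm{w}'\leq(1+\eta)\norm{w}_A$. Composition with $(f_1,\ldots,f_N)$ shows that $\norm{w}_A\leq\norm{w}'$. Apply Proposition~\ref{curve} to these points. The quotient norm for $H^\infty(V)$ then lies between $(1+\eta)^{-1}\norm{w}'$ and $\norm{w}'$.
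\end{proof}

\section{The failure of Carleson's theorem}\label{failure}

\subsection{Construction of the surface}
For $\nu\geq1$ put
\[
L_\nu=\nu+2,\qquad R_\nu=e^{L_\nu},\qquad n_\nu=\lceil R_\nu L_\nu^2\log L_\nu\rceil,\qquad X_\nu=X(n_\nu,R_\nu).
\]
Let $V_\nu$, $u_\nu$ and $r_\nu$ be given by Proposition~\ref{curve} for $X_\nu$, with $\eta=1$. Let $\beta_\nu$ be the product of the degrees of $u_1,\ldots,u_\nu$, multiplied by the sum of their numbers of critical values. Choose $t_\nu\downarrow0$ with $\sum_\nu\beta_\nu t_\nu<\infty$.

Next choose automorphisms $\psi_\nu$ of $\bb{D}$, and put $\lambda_\nu=\psi_\nu(0)$ and $D_\nu=\psi_\nu(r_\nu\bb{D})$. By taking $\abs{\lambda_\nu}$ successively close enough to $1$, we can arrange that the disks $D_\nu$ are disjoint and that
\begin{equation}\label{sparse}
D_\nu\subseteq\{\abs{\lambda}>e^{-t_\nu}\},\qquad(n_\mu+n_\nu)e^{-h(\lambda_\mu,\lambda_\nu)/2}\leq4^{-\nu}\quad(\mu<\nu).
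\end{equation}
The critical values of $v_\nu:=\psi_\nu\circ u_\nu$ lie in $D_\nu$. Their union $\Sigma$ is a closed discrete subset of $\bb{D}$ that omits $0$.

Our surface is a component of the fiber product of all the maps $v_\nu$. To be precise, choose $p_\nu\in v_\nu^{-1}(0)$. The fundamental group of $\bb{D}\setminus\Sigma$ acts on each fiber $v_\nu^{-1}(0)$. Let $\pi:W'\to\bb{D}\setminus\Sigma$ be the connected covering that corresponds to the intersection of the stabilizers of the $p_\nu$. There are holomorphic maps $\pi_\nu:W'\to V_\nu$ with $v_\nu\circ\pi_\nu=\pi$, and together they separate the points of each fiber of $\pi$.

A small loop around a point of $\Sigma$ acts trivially on the fibers of all but one of the $v_\nu$. It therefore acts with finite order on the fiber of $\pi$. Filling in the punctures over $\Sigma$ gives a connected Riemann surface $W$, to which $\pi$ and the $\pi_\nu$ extend holomorphically. As $\pi$ is bounded and nonconstant, $W=\bb{D}/\Gamma$ for a torsion-free Fuchsian group of convergence type, and $H^\infty(W)=H^\infty_\Gamma$.

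\begin{lemma}\label{components}
Let $D$ be a relatively compact disk in $\bb{D}$ that meets $D_\nu$ only for $\nu$ in a finite set $I$, and let $W_0$ be a component of $\pi^{-1}(D)$. Then $\pi:W_0\to D$ is a branched covering of degree at most $\prod_{\nu\in I}\deg u_\nu$. If $D=D_\nu$, then $\pi_\nu$ maps $W_0$ conformally onto $V_\nu(r_\nu)$.
\end{lemma}

\begin{proof}
If $\nu\notin I$, then $v_\nu$ is a trivial covering over $D$, and $\pi_\nu(W_0)$ lies in a single sheet. Hence the maps $\pi_\nu$ with $\nu\in I$ already separate the fibers of $W_0$ over $D\setminus\Sigma$. This proves the first claim.

If $D=D_\nu$, then $I=\{\nu\}$. The map $\pi_\nu:W_0\to v_\nu^{-1}(D_\nu)=V_\nu(r_\nu)$ is proper and is injective off a finite set. Its target is connected, so it is biholomorphic.
\end{proof}

\begin{lemma}\label{widomtype}
The surface $W$ is of Widom type.
\end{lemma}

\begin{proof}
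Choose $o\in\pi^{-1}(0)$ and let $W(t)=\{g(\cdot,o)>t\}$. This set is connected, and $g(\cdot,o)\leq-\log\abs{\pi}$. Hence $W(t)$ lies in one component $W_0$ of $\pi^{-1}(e^{-t}\bb{D})$. By the minimum principle, $W\setminus W(t)$ has no compact component. So the first homology of $W(t)$ injects into that of $W$, and therefore into that of $W_0$.

Suppose that $t\geq t_{\nu+1}$. By~\eqref{sparse}, the disk $e^{-t}\bb{D}$ misses $D_\mu$ for all $\mu>\nu$. Lemma~\ref{components} and the Riemann--Hurwitz formula then give $b(t)\leq\beta_\nu$. In the same way, $b(t)=0$ for $t\geq t_1$. Thus $\int_0^\infty b(t)\,dt\leq\sum_\nu\beta_\nu t_\nu<\infty$.
\end{proof}

\subsection{The sequence}

\begin{proof}[Proof of Theorem~\ref{main}]
For each $\nu$ choose a component $W_\nu$ of $\pi^{-1}(D_\nu)$. By Lemma~\ref{components}, it contains a set $S_\nu$ that $\pi_\nu$ maps bijectively onto $X_\nu$. Our sequence lists the points of $S_1,S_2,\ldots$, each lifted to $\bb{D}$.

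The map $\pi_\nu$ sends all of $W$ into the polydisk. By~\eqref{far}, distinct points of $S_\nu$ are therefore at distance at least $2L_\nu$ relative to $H^\infty(W)$. Since $\pi=\lambda_\nu$ on $S_\nu$, points of $S_\mu$ and $S_\nu$ are at distance at least $h(\lambda_\mu,\lambda_\nu)\geq1$ when $\mu\neq\nu$. In particular, the sequence is separated.

If the $j$-th point lies in $S_\nu$, then~\eqref{sparse} gives
\[
\sum_{k\neq j}e^{-d_{jk}}\leq\frac{n_\nu}{R_\nu^2}+\nu4^{-\nu},\qquad
\sum_{k\neq j}d_{jk}^{-q}e^{-d_{jk}/2}\leq\frac{n_\nu}{(2L_\nu)^qR_\nu}+\nu4^{-\nu}.
\]
For $q>2$ both bounds tend to $0$ as $\nu\to\infty$. This proves (1) and (2).

Suppose that the sequence is a union of $K$ interpolating sequences, with constants at most $M$. For each $\nu$, one of them contains at least $n_\nu/K$ points of $S_\nu$. Restrict its interpolants to $W_\nu\cong V_\nu(r_\nu)$ and apply Proposition~\ref{curve}. We find that the corresponding subset of $X_\nu$ has interpolation constant at most $2M$ in the polydisk. For large $\nu$, Corollary~\ref{lower} now yields
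\[
R_\nu L_\nu^2\log L_\nu\leq n_\nu\leq4KM^2R_\nu(1+L_\nu)^2,
\]
which is false. This proves (3).
\end{proof}

\section{Plane domains}\label{plane}

In the plane, a node has a peak function that decays away from a disk around it. Consequently only a few of the pairs of nodes are needed in Lemma~\ref{tournament}. The sizes of the disks are determined by analytic capacity.

\subsection{Estimates by analytic capacity}
In this section $\gamma$ denotes analytic capacity, $B(x,r)$ is a closed disk, and $C$ is a constant that may change from line to line. In this subsection all constants are absolute. We use three known facts. The first two can be found in~\cite[Chapter~VIII]{gamelin1}, and the third is Tolsa's theorem~\cite{tolsa}.
\begin{enumerate}
\item[(i)] If $g$ is bounded and holomorphic off a compact set $K$ and $g(\infty)=0$, then $\abs{g(z)}\leq\gamma(K)\norm{g}_\infty/\operatorname{dist}(z,K)$.
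\item[(ii)] Let $f\in L^\infty(\bb{C})$ and let $\chi$ be smooth with support in a disk of radius $r$. Vitushkin's localization $T_\chi f$ is the function that vanishes at infinity and satisfies $\bar\partial T_\chi f=\chi\bar\partial f$. It obeys $\norm{T_\chi f}_\infty\leq Cr\norm{\nabla\chi}_\infty\norm{f}_\infty$.
\item[(iii)] For any finite family of compact sets, $\gamma(\bigcup_iK_i)\leq C\sum_i\gamma(K_i)$.
\end{enumerate}

Let $E=\bb{C}\setminus\Omega$. For $x\in\Omega$ and $m,n\in\bb{Z}$ put
\[
c_m(x)=2^{-m}\gamma(E\cap B(x,2^m))\in[0,1],\qquad\ell_n(x)=\sum_{m\leq n}c_m(x).
\]
The sum has only finitely many nonzero terms. Let $A_m(x)$ be the annulus $\{2^{m-2}\leq\abs{z-x}\leq2^m\}$ and put $b_m(x)=2^{-m}\gamma(E\cap A_m(x))$. By (iii) we have $c_n(x)\leq C\sum_{m\leq n}2^{m-n}b_m(x)$, and so
\begin{equation}\label{annuli}
\sum_{m\leq n}b_m(x)\leq\ell_n(x)\leq C\sum_{m\leq n}b_m(x).
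\end{equation}

The next two lemmas are quantitative forms of the arguments used in the peak point criteria of Melnikov and Curtis; see~\cite[Chapter~VIII]{gamelin1}.

\begin{lemma}\label{upper}
There is a constant $C_0\geq1$ such that, for all $x,y\in\Omega$ and $n\in\bb{Z}$,
\[
\rho(x,y)\leq C_0\left(\ell_n(x)+\ell_n(y)+2^{-n}\abs{x-y}\right).
\]
\end{lemma}

\begin{proof}
We may assume that $\abs{x-y}\leq2^{n-5}$. Let $f$ be in the unit ball of $H^\infty(\Omega)$, extended by $0$ on $E$. Choose $\chi$ with support in $B(x,2^{n-2})$, equal to $1$ on $B(x,2^{n-3})$, and with $\abs{\nabla\chi}\leq C2^{-n}$.

Away from $x$ we can write $\chi=\sum_{m\leq n}\chi_m$, where $\chi_m$ is supported in $A_m(x)$ and $\abs{\nabla\chi_m}\leq C2^{-m}$. Since $f$ is holomorphic near $x$, we have $T_\chi f=\sum_mT_{\chi_m}f$, with finitely many nonzero terms. By (i) and (ii), $\abs{T_{\chi_m}f(x)}\leq Cb_m(x)$. Hence $\abs{T_\chi f(x)}\leq C\ell_n(x)$. Using annuli centered at $y$ we get $\abs{T_\chi f(y)}\leq C\ell_n(y)$.

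The function $f-T_\chi f$ is bounded by $C$ and is holomorphic inside $B(x,2^{n-3})$. Its values at $x$ and $y$ differ by at most $C2^{-n}\abs{x-y}$.
\end{proof}

\begin{lemma}\label{peak}
For $x\in\Omega$ and $n\in\bb{Z}$ there exists $G\in H^\infty(\Omega)$ such that
\[
G(x)\geq\frac{\ell_n(x)}C,\qquad\abs{\im G}\leq C,\qquad\abs{G}\leq\ell_n(x)+C,\qquad\abs{G(z)}\leq\frac{C2^n}{\abs{z-x}}.
\]
Moreover, if $y\in\Omega$ and $\abs{x-y}\geq2^n$, then $\ell_n(x)\leq C(1+d(x,y))$.
\end{lemma}

\begin{proof}
Let $F_m$ be the Ahlfors function of $E\cap A_m(x)$, taken to be $0$ on the bounded components of the complement. Put $g_m(z)=b_m(x)-2^{-m}(z-x)F_m(z)$. Then $g_m(\infty)=0$, and $\abs{g_m}\leq3$ on $B(x,2^{m+1})$. By the Schwarz lemma and the definition of $g_m$,
\[
\abs{g_m(z)}\leq\frac{6\cdot2^m}{\abs{z-x}},\qquad\abs{g_m(z)-b_m(x)}\leq2^{-m}\abs{z-x}.
\]
Let $G=\sum_{m\leq n}g_m$. Use the first inequality when $2^m\leq\abs{z-x}$ and the second otherwise. We see that $G(z)$ lies within distance $C$ of the interval $[0,\ell_n(x)]$. The decay of $G$ follows from the first inequality, and the lower bound for $G(x)$ follows from~\eqref{annuli}.

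The function $\exp(G/C)$ maps $\Omega$ into $\bb{H}$, and $\abs{G(y)}\leq C$ when $\abs{x-y}\geq2^n$. The last claim now follows from the inequality in~\eqref{cosh}.
\end{proof}

\subsection{Counting nodes}
Consider finitely many nodes with $\rho_{jk}\geq\delta$ for $j\neq k$. From now on, constants may depend on $\delta$. Put $\eta=\delta/(8C_0)$. Let $n_k$ be the least integer with $\ell_{n_k}(x_k)\geq\eta$, and put $r_k=2^{n_k}$. Letting $n\to\infty$ in Lemma~\ref{upper} shows that $n_k$ exists for all nodes but at most one. We set that node aside until the end of the section.

\begin{lemma}\label{count}
Fix $j$ and let $T,s\geq1$. Then the set
\[
S=\{k\neq j:\abs{x_j-x_k}\leq Tr_k,\ d_{jk}\leq s\}
\]
has at most $CT^4s$ elements.
\end{lemma}

\begin{proof}
We may assume that $T=2^t$ for an integer $t\geq0$. Fix an integer $K$ with $C_02^{1-K}\leq\delta/4$, and put $w=2t+K+1$. We make three observations.

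(a) \textit{At most $CT^2$ elements of $S$ share a value of $n_k$.} If $k\neq k'$ and $n_k=n_{k'}=n$, then Lemma~\ref{upper} at the scale $n-1$ gives $\abs{x_k-x_{k'}}\geq2^n/C$. All such points lie in $B(x_j,T2^n)$.

(b) \textit{If $k\in S$, then $\ell_{n_k}(x_j)\leq Cs$.} Choose $n$ with $2^n\leq\abs{x_j-x_k}<2^{n+1}$. By Lemma~\ref{peak}, $\ell_n(x_j)\leq Cs$. For $n<m\leq n_k-2$ we have $B(x_j,2^m)\subseteq B(x_k,2^{m+1})$, so that $c_m(x_j)\leq2c_{m+1}(x_k)$. These terms add up to at most $2\eta$. At most two terms remain.

(c) \textit{If $k,k'\in S$ are distinct and $n_k\leq n_{k'}$, then}
\[
\sum_{m=n_k}^{n_{k'}+w}c_m(x_j)\geq\frac\eta T.
\]
To see this, put $n=n_{k'}+t+K$, so that $\abs{x_k-x_{k'}}\leq2^{n+1-K}$. Lemma~\ref{upper} gives $\ell_n(x_k)+\ell_n(x_{k'})\geq6\eta$. Hence $\sum_{m=n_i}^nc_m(x_i)\geq2\eta$ for some $i\in\{k,k'\}$. For $m\geq n_i$ we have $B(x_i,2^m)\subseteq B(x_j,2^{m+t+1})$, and so $c_m(x_i)\leq2Tc_{m+t+1}(x_j)$. This proves (c).

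Now list $S$ in nondecreasing order of $n_k$, and add the inequalities (c) over consecutive pairs. By (a), each index $m$ occurs at most $CT^2w$ times. By (b), the numbers $c_m(x_j)$ that occur have sum at most $Cs+w$. Therefore
\[
(\#S-1)\frac\eta T\leq CT^2w(s+w).
\]
Since $w^2\leq CT$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{planar}]
It suffices to treat finite sets. Constants may now depend on $q$ and $Q$ as well as $\delta$. Number the nodes so that $r_1\leq r_2\leq\cdots$, and put $s_{jk}=1+d_{jk}$ and $\beta=(q-1)/5$. For $j<k$, join $j$ and $k$ if
\[
\abs{x_j-x_k}\leq s_{jk}^\beta r_k,
\]
and in that case put $a_{jk}=s_{jk}^{-q}$ and $a_{kj}=s_{jk}^qe^{-d_{jk}}$.

Fix $j$. The sum of $a_{jk}$ over the neighbors $k<j$ is at most $Q$. By Lemma~\ref{count}, there are at most $C2^{(1+4\beta)i}$ neighbors $k>j$ with $2^i\leq s_{jk}<2^{i+1}$. The sum of $a_{jk}$ over the neighbors $k>j$ is thus at most $C\sum_{i\geq0}2^{-\beta i}$. Consequently, the functions of Lemma~\ref{tournament} satisfy $U_j(x_j)\geq1/C$.

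For $z\in\Omega$ and $T\geq1$ let $S_T(z)=\{j:\abs{z-x_j}\leq Tr_j\}$. Let $I$ be an independent subset of $S_T(z)$, with least element $j$. Every other $k\in I$ satisfies
\[
s_{jk}^\beta r_k<\abs{x_j-x_k}\leq2Tr_k.
\]
Lemma~\ref{count} therefore gives $\#I\leq CT^{4+1/\beta}$. By Lemma~\ref{tournament},
\begin{equation}\label{overlap}
\sum_{j\in S_T(z)}\abs{U_j(z)}\leq CT^{4+1/\beta}.
\end{equation}

Since $\eta\leq\ell_{n_j}(x_j)\leq2$, Lemma~\ref{peak} provides $\varphi_j\in H^\infty(\Omega)$ with
\[
\varphi_j(x_j)=1,\qquad\abs{\varphi_j(z)}\leq C\min\left(1,\frac{r_j}{\abs{z-x_j}}\right).
\]
Fix an integer $p>4+1/\beta$ and put $h_j=\varphi_j^pU_j/U_j(x_j)$. Group the nodes according to the least integer $t\geq0$ with $j\in S_{2^t}(z)$. From~\eqref{overlap} we get
\[
\sum_j\abs{h_j(z)}\leq C\sum_{t\geq0}2^{-pt}\,2^{(4+1/\beta)t}\leq C.
\]
For the node that was set aside, if there is one, take $h_j=1$. The hypotheses give a lower bound for $\prod_{k\neq j}\rho_{jk}$ in terms of $\delta$ and $Q$, and Lemma~\ref{beurling} completes the proof.
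\end{proof}

\section{Two Examples}\label{examples}

\subsection{Polydisks of large dimension}
For $0<\delta<1$, let $M(N,\delta)$ be the supremum of the interpolation constants of finite subsets of $\bb{D}^N$ with $\prod_{k\neq j}\rho_{jk}\geq\delta$ for all $j$. By~\cite{bcl}, this number is finite.

\begin{prop}
For $N\geq2$ we have $M(N,\delta)\geq c(\delta)N^{1/8}/\log N$, where $c(\delta)>0$. The open unit ball of $c_0$ contains a sequence that satisfies~\eqref{C} and is not interpolating.
\end{prop}

\begin{proof}
We may assume that $N\geq6$. Let $n$ be the largest integer with $\binom n2\leq N$, and put $R^2=2n/(1-\delta)$. Regard $X(n,R)$ as a subset of $\bb{D}^N$ by making the extra coordinates constant. By~\eqref{far}, it satisfies $\prod_{k\neq j}\rho_{jk}\geq1-2n/R^2=\delta$. By Corollary~\ref{lower}, its interpolation constant is at least $c(\delta)n^{1/4}/\log n$.

For the second claim take the points $(\lambda_\nu,x,0,0,\ldots)$, where $\lambda_\nu$ and $X_\nu$ are as in Section~\ref{failure} and $x\in X_\nu$ is written in disk coordinates. The estimates in the proof of Theorem~\ref{main} apply without change.
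\end{proof}

\subsection{Strong separation in the bidisk}
Carleson's condition has a second, weaker reading. A sequence is \textit{strongly separated} if there are uniformly bounded functions $f_j$ with $f_j(x_j)=1$ and $f_j(x_k)=0$ for $k\neq j$. Its relation to interpolation on the bidisk is considered by Agler and McCarthy~\cite{aglermccarthy}. For this reading two variables are enough for a counterexample. We include the short argument without claiming priority for it.

\begin{prop}
There is a strongly separated sequence in $\bb{D}^2$ that is not interpolating for $H^\infty(\bb{D}^2)$.
\end{prop}

\begin{proof}
Let $Z_k=\{z:z^{4^k}=1/2\}$ and let $b_k$ be the Blaschke product with zero set $Z_k$. For $a\in Z_k$ and $l<k$, direct computation gives
\[
1-\abs{b_l(a)}\leq3\cdot4^{l-k}\log2,\qquad(1-\abs{a}^2)\abs{b_k'(a)}\geq\tfrac43\log2.
\]
Hence the Blaschke product $B_a$ with zero set $(Z_1\cup\cdots\cup Z_k)\setminus\{a\}$ satisfies $\abs{B_a(a)}\geq1/4$.

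Put $S_n=\bigcup_{k=1}^nZ_k\times Z_{n+1-k}$. For $(a,b)\in S_n$, the function $B_a(z)B_b(w)$ vanishes at every other point of $S_n$. So the sets $S_n$ are strongly separated, uniformly in $n$.

Let $M$ be the interpolation constant of $S_n$, and let $\kappa_x$ denote the normalized Szeg\"o kernel of the bidisk. Applying adjoints of multipliers and averaging over signs gives $\norm{\sum_{x\in S_n}c_x\kappa_x}^2\leq M^2\sum\abs{c_x}^2$. Testing against the constant function, we get
\[
M^2\geq\sum_{(a,b)\in S_n}(1-\abs{a}^2)(1-\abs{b}^2)\geq n.
\]

Finally, move the sets $S_n$ rapidly towards the boundary by automorphisms of the first variable. This can be done so that, for each $n$, the Blaschke product formed from the first coordinates of all the other sets has modulus at least $1/2$ on the $n$-th set. The union is then strongly separated and is not interpolating.
\end{proof}

Three questions remain open. The first is whether Theorem~\ref{planar} holds with $q=0$, that is, whether Carleson's condition itself is sufficient on every plane domain. The second is the exact power of the logarithm for general algebras: a bound on $\sum_kd_{jk}^{-q}e^{-d_{jk}/2}$ suffices for separated sequences when $q=0$ and does not suffice when $q>2$. The third is the true order of growth of $M(N,\delta)$ with the dimension.

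\end{document}
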